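\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cl}{cl}

\title{A Hilbert basis theorem for equations over skew fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

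\begin{document}

\begin{abstract}
We show that the free skew field and the Weyl skew fields are equationally noetherian in characteristic zero, by proving a basis theorem for differential equations of infinite order.
\end{abstract}

\maketitle

\section{Introduction}

An {\bf equation} over a ring $R$ in unknowns $y_1,\dots,y_n$ is a finite sum of words $c_0y_{i_1}c_1\cdots y_{i_d}c_d$, with $c_j\in R$, set equal to zero. The ring $R$ is {\bf equationally noetherian} if every system of equations in finitely many unknowns has the same solutions in $R$ as one of its finite subsystems. The same definition applies to groups and other algebraic structures. It is the finiteness condition on which algebraic geometry over such structures rests \cite{DMR}. Here is some of its history:
\begin{itemize}
\item Fields are equationally noetherian by Hilbert's basis theorem, and hence so is anything that embeds in a matrix ring over a field. Albert--Lawrence \cite{AL} and Guba \cite{Guba} deduced Ehrenfeucht's conjecture on word equations from Hilbert's theorem.
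\item The Ritt--Raudenbush theorem \cite{Ritt} gives the corresponding statement for algebraic differential equations in characteristic zero. Using differential algebra, Mikhalev--Mustafa--Umirbaev \cite{MMU} showed that the Witt algebras and the symplectic Poisson algebras are equationally noetherian.
\item Finiteness questions for equations over free associative and free Lie algebras were raised by Plotkin \cite{Plotkin} and by Daniyarova--Myasnikov--Remeslennikov \cite[Problems 7.6 and 7.7]{DMR}. Sela \cite{Sela} has begun a study of the solution sets in the associative case.
\end{itemize}
This paper concerns skew fields. Those of finite dimension over their center are covered by Hilbert's theorem. We know of no earlier equationally noetherian example of infinite dimension, and the question appears to have been open even for the first Weyl algebra. We settle it for the standard examples in characteristic zero.

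\begin{theorem} \label{thm:skew}
Let $k$ be a field of characteristic zero. The following skew fields are equationally noetherian:
\begin{enumerate}[\indent \rm (a)]
\item the free skew field over $k$ on any set of generators;
\item the skew field of fractions of the ring of differential operators $k[\partial_1,\dots,\partial_r]$, for any commuting derivations $\partial_1,\dots,\partial_r$ of $k$, and in particular every Weyl skew field;
\item the skew field of fractions of $U(\fg)$, for any finite dimensional Lie algebra $\fg$ over $k$.
\end{enumerate}
\end{theorem}

The coefficients of the equations are arbitrary, and nothing is assumed about the solutions: in (a) they are noncommutative rational functions of unbounded complexity, and in (b) they are fractions of operators of unbounded order. The property passes to subrings, so it holds for the Weyl algebras and for $U(\fg)$. For the same reason, (a) contains the characteristic zero case of the two problems from \cite{DMR}.

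The Ritt--Raudenbush theorem does not apply here, because the symbol of a product of operators involves derivatives of all orders of the symbols of the factors. We therefore prove a stronger basis theorem. Let $K$ be a field with a finite set $\Delta$ of commuting derivations, and let $K\{y_1,\dots,y_n\}$ be the ring of differential polynomials. An element of $K\{y_1,\dots,y_n\}[[t]]$ may have infinite order and infinite degree, but it can be evaluated at any $u\in L[[t]]^n$, where $L$ is a $\Delta$-field containing $K$ and $t$ is a constant. We write $\ord$ for the $t$-adic order.

\begin{theorem} \label{thm:basis}
Suppose that $K$ has characteristic zero, and let $I$ be a non-empty subset of $K\{y_1,\dots,y_n\}[[t]]$. There is a finite subset $I_0$ of $I$ such that
\[
\ord g(u) \ge \min_{f\in I_0} \ord f(u)
\]
for all $g\in I$, all $\Delta$-field extensions $L$ of $K$, and all $u\in L[[t]]^n$.
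\end{theorem}

Theorem~\ref{thm:skew} also has a purely ring-theoretic consequence:

\begin{corollary} \label{cor:hopf}
Let $D$ be one of the skew fields in Theorem~\ref{thm:skew}. Every surjective endomorphism of a finitely generated subring of $M_s(D)$ is injective.
\end{corollary}

\begin{example}
Not every skew field of characteristic zero is equationally noetherian, as one sees by adapting an example from \cite{BMR}. Let $F$ be the free group on $a,b$. The wreath product $F\wr\bZ$ is orderable, so it embeds in a skew field of Malcev--Neumann series over $\bQ$. Let $c$ generate $\bZ$. For $j\ge1$, consider the equation saying that $y_1$ commutes with $y_3^jy_2y_4^j$. The point $(c^Nac^{-N},b,c,c^{-1})$ satisfies all of these equations except the one with $j=N$.
\end{example}

Our method does not treat positive characteristic. It handles systems in which finitely many expressions in the unknowns are inverted, since each inverse can be named by a new unknown, but not systems with infinitely many such inversions.

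\subsection{Overview of proof}

Theorem~\ref{thm:skew} follows from Theorem~\ref{thm:basis} by embedding skew fields in Laurent series fields equipped with a star product. To prove Theorem~\ref{thm:basis}, we put an ultrafilter on a sequence of points and study rings of functions on that sequence. We consider families of such rings in which, after discarding a negligible set of points, every subset has an element of least order and division by that element is possible. A base of this kind behaves much like a field. We show that any function $y$ can be adjoined to such a family, by induction on the number of derivations.

With no derivations, this is a flattening argument in the spirit of \cite{BL}. In general, the inductive hypothesis lets us adjoin every simple root of a differential equation, since such a root is determined by Cauchy data involving one derivation fewer. We then expand $y$ around well-chosen simple roots, lowering a multiplicity each time. This last step is the Tschirnhaus transformation familiar from local uniformization \cite{Zariski}. Similar multiplicity arguments for ordinary differential polynomials appear in \cite{ADH}.

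\subsection{Application}

Theorem~\ref{thm:basis} has content even when $t$ does not appear in the equations. Let $J$ be a differential ideal of $K\{y_1,\dots,y_n\}$. Each $g\in\sqrt{J}$ has a power in $J$, but in general no single exponent works for all $g$ \cite{Kolchin}. For orders of vanishing, a single exponent does work. Apply the theorem to $I=\sqrt{J}$, and choose $N$ with $f^N\in J$ for all $f\in I_0$. We obtain the uniform \L ojasiewicz inequality
\[
N \cdot \ord g(u) \ge \min_{f\in J}\ord f(u) \qquad \text{for all $g\in\sqrt{J}$ and $u\in L[[t]]^n$.}
\]

\section{Preliminaries from differential algebra}

From now on all fields have characteristic zero, and rings are commutative until \S\ref{s:star}.

Let $B$ be a ring and $Y$ a set of variables, with a fixed monomial order. A polynomial in $B[Y]$ is {\bf monic} if its leading coefficient is $1$. Division with remainder by finitely many monic polynomials is valid over any $B$.

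\begin{proposition} \label{prop:basis}
Let $H\in B[Y]$ be monic. Then $B[Y][1/H]$ has a $B$-basis consisting of all monomials together with the fractions $M/H^j$, where $j\ge1$ and $M$ is a monomial not divisible by the leading monomial of $H$.
\end{proposition}

\begin{proof}
These elements span, by repeated division by $H$. Suppose that $P+\sum_{j=1}^d P_j/H^j=0$, where no monomial of any $P_j$ is divisible by the leading monomial of $H$. Then $P_d$ is a multiple of $H$, and so it is zero. Independence follows by induction on $d$.
\end{proof}

Suppose now that $B$ is $t$-adically complete, for some non-zerodivisor $t\in B$. An indexed family of elements of $B$ is {\bf null} if, for each $n$, all but finitely many of its entries lie in $t^nB$. Let $B\langle Y\rangle$ be the $t$-adic completion of $B[Y]$. It consists of the series whose coefficients form a null family.

\begin{proposition} \label{prop:division}
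Let $F_1,\dots,F_s\in B\langle Y\rangle$ be congruent modulo $t$ to monic polynomials with leading monomials $M_1,\dots,M_s$. Every element of $B\langle Y\rangle$ is congruent modulo $(F_1,\dots,F_s)$ to a series in which no monomial is divisible by any $M_i$.
\end{proposition}

\begin{proof}
By polynomial division, any series has the form $\sum Q_iF_i+P+tG$, where $P$ is a polynomial of the required kind. Repeat with $G$, and pass to the limit.
\end{proof}

Let $\Delta=\{\partial_1,\dots,\partial_m\}$ be a set of commuting derivations, let $\Theta$ be the set of monomials in $\Delta$, and write $|\theta|$ for the degree of $\theta\in\Theta$. Suppose $\Delta$ acts on $B$ and kills $t$. For a single differential indeterminate $Y$, we have the rings $B\{Y\}=B[\Theta Y]$ and $B\langle\Theta Y\rangle$ in the variables $\theta Y$. We write $F_\theta$ for the partial derivative of $F$ with respect to the variable $\theta Y$, and $F(z)$ for the result of substituting $\theta z$ for each $\theta Y$.

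A $\Delta$-field $L$ is {\bf linearly surjective} if every non-zero element of the ring $L[\Delta]$ of linear differential operators maps $L$ onto $L$.

\begin{proposition} \label{prop:surj}
Every $\Delta$-field has a linearly surjective extension.
\end{proposition}

\begin{proof}
Let $P\in L[\Delta]$ be non-zero and let $b\in L$. Since $L[\Delta]$ is a domain, the linear forms $\theta PY$ are linearly independent. The quotient of $L\{Y\}$ by the elements $\theta(PY-b)$ is therefore a polynomial ring over $L$, and its fraction field contains a solution of $PY=b$. Now iterate this construction transfinitely.
\end{proof}

We need a differential form of Hensel's lemma; compare \cite{Scanlon}.

\begin{proposition} \label{prop:hensel}
Let $L$ be linearly surjective, let $F\in L[[t]]\langle\Theta Y\rangle$, and let $z\in L[[t]]$. Suppose that some $F_\theta(z)$ is a unit and that $F(z)\equiv0 \pmod{t^e}$, with $e\ge1$. Then $F(a)=0$ for some $a\equiv z\pmod{t^e}$.
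\end{proposition}

\begin{proof}
The reduction of $\sum_\theta F_\theta(z)\theta$ modulo $t$ is a non-zero operator $P\in L[\Delta]$. For $w\in L$ we have $F(z+t^ew)\equiv F(z)+t^ePw\pmod{t^{e+1}}$, and we can choose $w$ to make this vanish. Repeat, and pass to the limit.
\end{proof}

\section{Small sets}

Fix a set $X$, an ultrafilter on $X$, and a linearly surjective $\Delta$-field $L_x$ for each $x\in X$. Members of the ultrafilter are called {\bf large}. Put
\[
\bA=\prod_{x\in X}L_x[[t]].
\]
In this ring, $f$ divides $g$ if and only if $\ord f_x\le\ord g_x$ for all $x$. In particular, $f$ divides $\theta f$ for all $\theta\in\Theta$. We say that $f$ {\bf dominates} a subset $I$ of $\bA$ if there is a large set $U$ such that $\ord f_x\le\ord g_x$ for all $x\in U$ and all $g\in I$. It is essential that $U$ does not depend on $g$.

Let $\ol{L}$ be the ultraproduct of the $L_x$. Taking constant terms gives a homomorphism of $\Delta$-rings $\bA\to\ol{L}$, written $f\mapsto\ol{f}$. We call $\ol{f}$ the {\bf residue} of $f$.

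A subring $B$ of $\bA$ is {\bf complete} if it contains $\bQ$ and all sums $\sum_{n\ge0}t^nb_n$ with $b_n\in B$. Such a ring is $t$-adically complete. For $F\in B\langle Y\rangle$, taking residues of coefficients gives a \emph{polynomial} $\ol{F}\in\ol{L}[Y]$. We write $\cl(S)$ for the smallest complete subring containing a set $S$. Its elements are the sums $\sum t^nb_n$ with $b_n\in\bQ[S]$.

\begin{definition}
A {\bf $\Delta$-family} is a non-empty collection $\cF$ of subsets of $\bA$, called {\bf small} sets, with the following properties. Here an element $f$ is called small if $\{f\}$ is.
\begin{enumerate}[\indent (F1)]
\item If $I$ is small and $I'|_U\subset I|_U$ for some large $U$, then $I'$ is small.
\item If $I$ and $I'$ are small, then so is $\cl(\Theta I\cup\Theta I')$.
\item Every non-empty small set is dominated by one of its elements.
\item If $f$ and $fI$ are small, where $I\subset\bA$, and $f_x\ne0$ on a large set, then $I$ is small.
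\end{enumerate}
A {\bf small ring} is a complete $\Delta$-stable subring of $\bA$ that is small.
\end{definition}

The union of a chain of $\Delta$-families is a $\Delta$-family, so every $\Delta$-family is contained in a maximal one. Our main technical result is the following.

\begin{theorem} \label{thm:max}
In a maximal $\Delta$-family, every element of $\bA$ is small.
\end{theorem}

We prove it here for $\Delta=\emptyset$, and in \S\ref{s:step} in general. Two operations will be used repeatedly. To {\bf shrink $X$} is to replace it by a large subset and restrict all data. By (F1), this identifies the $\Delta$-families on the two sets. To {\bf enlarge} a small ring is to replace it by a small ring containing it. By (F2), we can enlarge it so as to contain any given small set.

Fix a $\Delta$-family $\cF$.

\begin{lemma} \label{lem:content}
Let $B$ be a small ring and let $J$ be a set of null families in $B$. After shrinking $X$ and enlarging $B$, either all entries of all members of $J$ vanish, or $J=cJ'$, where $J'$ is a set of null families in $B$, and $c$ is an entry of a member of $J$ with $c_x\ne0$ for all $x$.
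\end{lemma}

\begin{proof}
Let $S$ be the set of non-zero entries, which we may assume is non-empty. Write each $b\in S$ as $t^{n(b)}b'$, with $b'\in B$ and $n(b)$ maximal. By (F3), after shrinking $X$ there is $c\in S$ dividing every $b$ in $\bA$, and there is $b_0\in S$ such that $b_0'$ divides every $b'$ in $\bA$. If $c$ vanishes on a large set, the first alternative holds. Otherwise we may assume that $c_x\ne0$ for all $x$.

Put $n_0=n(b_0)$. Then $c$ divides $t^{n_0}b_0'$, and hence divides every $t^{n_0}b'$. By (F4), we can enlarge $B$ to contain all the quotients $b/c$ and $t^{n_0}b'/c$. Now $b/c\in t^{n(b)-n_0}B$ whenever $n(b)\ge n_0$. Thus each member of $J$ remains null after division by $c$.
\end{proof}

\begin{lemma} \label{lem:monic}
Let $B$ be a small ring and let $F\in B\langle Y\rangle$ have $\ol{F}\ne0$. After shrinking $X$ and enlarging $B$, we have $F=uH+tG$, where $u$ is a unit of $B$, $G\in B\langle Y\rangle$, and $H$ is a monic polynomial with the same monomials as $\ol{F}$.
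\end{lemma}

\begin{proof}
Only finitely many coefficients $b$ of $F$ lie outside $tB$. After shrinking $X$, each of these is either a unit of $\bA$ or divisible by $t$ in $\bA$. By (F4), we can adjoin $1/b$ or $b/t$ to $B$ accordingly.
\end{proof}

\begin{proposition} \label{prop:fg}
Let $B$ be a small ring, let $Y$ be a finite set of variables, and let $\fa$ be an ideal of $B\langle Y\rangle$. After shrinking $X$ and enlarging $B$, the ideal generated by $\fa$ is finitely generated.
\end{proposition}

\begin{proof}
Suppose we are given elements $F_1,\dots,F_s\in\fa$ as in Proposition~\ref{prop:division}, where $s=0$ is allowed. Let $\fm\subset\bQ[Y]$ be the ideal generated by $M_1,\dots,M_s$. We use noetherian induction on $\fm$, allowing $X$, $B$, and $\fa$ to vary.

By Proposition~\ref{prop:division}, we have $\fa=(F_1,\dots,F_s)+(J)$, where the series in $J$ involve no monomial of $\fm$. Apply Lemma~\ref{lem:content} to $J$. In the first alternative we are done. In the second, $J=cJ'$, the series in $J'$ involve no monomial of $\fm$, and one of them has a coefficient equal to $1$. Put $\fa'=(F_1,\dots,F_s)+(J')$. By Lemma~\ref{lem:monic}, we may assume that $\fa'$ contains a series congruent modulo $t$ to a monic polynomial whose leading monomial is not in $\fm$. By induction, $\fa'$ becomes finitely generated. Hence so does $\fa=(F_1,\dots,F_s)+c\fa'$.
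\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max} for $\Delta=\emptyset$]
Let $\cF$ be maximal. Let $\cG$ consist of the sets that, after shrinking $X$, lie in a ring $R=\cl(B\cup T)$, where $B$ is a small ring and $T$ is any finite subset of $\bA$. Then $\cG$ contains $\cF$ and all finite sets, so it is enough to show that $\cG$ is a $\Delta$-family. Conditions (F1) and (F2) are clear.

Let $I\subset R$ be non-empty. The ring $R$ is a quotient of some $B\langle Y\rangle$ with $Y$ finite. By Proposition~\ref{prop:fg}, after shrinking $X$ and enlarging $B$ we have $I\subset g_1R+\dots+g_sR$ with $g_i\in I$. One of the $g_i$ dominates the others, and therefore dominates $I$. This proves (F3).

For (F4), apply the same argument to $fI$. We get $fI\subset fg_1R+\dots+fg_sR$ with $g_i\in I$. After shrinking $X$ we can cancel $f$, and so $I\subset\cl(B\cup T\cup\{g_1,\dots,g_s\})$.
\end{proof}

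\section{The inductive step} \label{s:step}

Suppose that $\Delta$ has $m\ge1$ elements and that Theorem~\ref{thm:max} holds for $m-1$ derivations. Fix a maximal $\Delta$-family $\cF$. The word ``small'' always refers to $\cF$.

\subsection{Simple roots are small}

\begin{lemma} \label{lem:descent}
Let $\Delta'$ be a basis of a hyperplane in the $\bQ$-vector space with basis $\Delta$, and let $\Theta'$ be the set of monomials in $\Delta'$. Let $B$ be a small ring and let $T\subset\bA$ be finite. Then every $\Delta$-stable subset of $\cl(B\cup\Theta'T)$ is small.
\end{lemma}

\begin{proof}
The fields $L_x$ are linearly surjective for $\Delta'$, and $\cF$ is a $\Delta'$-family. Let $\cF'$ be a maximal $\Delta'$-family containing $\cF$. By the inductive hypothesis, $\cl(B\cup\Theta'T)$ belongs to $\cF'$. Put
\[
\cG=\{I\subset\bA \mid \Theta I\in\cF'\}.
\]
This contains $\cF$ and the sets in the statement. By maximality, it is enough to show that $\cG$ is a $\Delta$-family.

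Conditions (F1)--(F3) follow at once from the same conditions for $\cF'$. For (F4), suppose that $\{f\}$ and $fI$ belong to $\cG$. We may assume that $f_x\ne0$ for all $x$. Every element $h$ of $\Theta f\cup\Theta(fI)$ is divisible by $f$ in $\bA$. The set $S$ of quotients $h/f$ belongs to $\cF'$, by (F4) for $\cF'$, and hence so does $\cl(S)$. The identity
\[
\partial(h/f)=(\partial h)/f-(h/f)\cdot(\partial f)/f
\]
shows that $\cl(S)$ is $\Delta$-stable. It contains $I$, so $\Theta I\in\cF'$.
\end{proof}

In particular, every element killed by $\Delta$ is small. This applies to $t^e=(t^{e(x)})_{x\in X}$ for any function $e\colon X\to\bN$.

\begin{lemma} \label{lem:cauchy}
Let $B$ be a small ring, let $Q\in B\{Y\}$ have order at most $r$, and let $G\in B\langle\Theta Y\rangle$. Suppose that $a\in\bA$ satisfies $Q(a)+tG(a)=0$, and that $Q_\theta(a)$ has non-zero residue for some $\theta$ with $|\theta|=r$. Then $a$ is small.
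\end{lemma}

\begin{proof}
For $\xi\in\bQ^m$, let $\xi^\theta$ be the value of the monomial $\theta$ at $\xi$. Choose $\xi\ne0$ so that
\[
s=\sum_{|\theta|=r}\xi^\theta Q_\theta(a)
\]
has non-zero residue, and shrink $X$ so that $s$ is a unit. Consider the linear functional on the $\bQ$-span of $\Delta$ that sends $\partial_i$ to $\xi_i$. Let $\Delta'$ be a basis of its kernel, and let $\eta$ be an element that it sends to $1$. Put
\[
C=\cl\big(B\cup\Theta'\{a,\eta a,\dots,\eta^ra,1/s\}\big), \qquad E=\cl(B\cup\Theta a\cup\{1/s\}).
\]
The ring $E$ is $\Delta$-stable and contains $C$. By Lemma~\ref{lem:descent}, it is enough to prove that $E=C$.

Modulo $\bQ$-linear combinations of operators $\theta'\eta^j$ with $\theta'\in\Theta'$ and $j<r$, a monomial $\theta$ equals $\xi^\theta\eta^r$ if $|\theta|=r$, and vanishes if $|\theta|<r$. Hence $\theta a\in C$ for $|\theta|\le r$, and the chain rule gives
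\[
\eta(Q(a))\in s\,\eta^{r+1}a+C.
\]
On the other hand, $\eta(Q(a))=-t\eta(G(a))$ lies in $tE$. Thus $\eta^{r+1}a$ lies in the $\Delta'$-stable ring $C+tE$. It follows that $\eta$ maps $s$, and then each generator of $C$, into this ring. So $C+tE$ is $\Delta$-stable. It therefore contains $\Theta a$, and we conclude that $E=C+tE$. Iterating this equality, every element of $E$ is a sum $\sum t^nc_n$ with $c_n\in C$. Hence $E=C$.
\end{proof}

\begin{lemma} \label{lem:approx}
Let $B$ be a small ring and let $z\in\bA$. Suppose there is $Q\in B\{Y\}$ with $\ol{Q}\ne0$ and $\ol{Q}(\ol{z})=0$. After shrinking $X$, there is a small element $a$ with $z-a\in t\bA$.
\end{lemma}

\begin{proof}
Choose such a $Q$ with $\ol{Q}$ of least total degree, and delete its terms of residue zero. Then $Q$ is not constant. Let $\theta Y$ be a variable of highest order occurring in it. The residue of $Q_\theta$ is a non-zero polynomial of smaller degree, so it does not vanish at $\ol{z}$. After shrinking $X$, we can apply Proposition~\ref{prop:hensel} in each factor of $\bA$ to get a root $a$ of $Q$ with $z-a\in t\bA$. This root is small by Lemma~\ref{lem:cauchy}.
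\end{proof}

\begin{proposition} \label{prop:root}
Let $B$ be a small ring, let $F\in B\langle\Theta Y\rangle$, and let $a\in\bA$. If $F(a)=0$ and some $F_\theta(a)$ has non-zero residue, then $a$ is small.
\end{proposition}

\begin{proof}
The non-zero polynomial $\ol{F}$ vanishes at $\ol{a}$. By Lemma~\ref{lem:approx}, we may write $a=a_0+ta_1$ with $a_0$ small and $a_1\in\bA$. Then $F(a_0)\in t\bA$. Enlarge $B$ to contain $a_0$ and $F(a_0)/t$. The series $F(a_0+tY)/t$ now belongs to $B\langle\Theta Y\rangle$ and vanishes at $a_1$. Modulo $t$ it equals
\[
F(a_0)/t+\sum_\theta F_\theta(a_0)\,\theta Y,
\]
so its residue has degree exactly one. By Lemma~\ref{lem:monic}, we may write it as $Q+tG$, where $Q$ is a polynomial of degree one whose non-zero coefficients all have non-zero residue. Lemma~\ref{lem:cauchy} shows that $a_1$ is small, and hence so is $a$.
\end{proof}

\subsection{Lowering the multiplicity}

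Suppose, for a contradiction, that some $y\in\bA$ is not small. A {\bf coordinate} is an element $z\in\bA$ such that $y=a+t^ez$ for some small $a$ and some $e\colon X\to\bN$. Thus $y$ is a coordinate, and no coordinate is small. If $z$ is a coordinate and $z=a+t^ez'$ with $a$ small, then $z'$ is again a coordinate. A {\bf chart} is a ring of the form
\[
R=\cl(B\cup\Theta z\cup\{1/w\}),
\]
where $B$ is a small ring, $z$ is a coordinate, and $w\in B[\Theta z]$ is a unit of $\bA$. Charts are $\Delta$-stable.

\begin{lemma} \label{lem:charts}
After shrinking $X$, any two charts are contained in a third. If an element of a chart is a unit of $\bA$, then it is a unit of a larger chart.
\end{lemma}

\begin{proof}
Let the charts have coordinates given by $y=a+t^ez=a'+t^{e'}z'$, and denominators $w$ and $w'$. After shrinking $X$, we may assume that $e\le e'$. Then $z=(a'-a)/t^e+t^{e'-e}z'$, and $(a'-a)/t^e$ is small by (F4). So both charts lie in a chart with coordinate $z'$ and denominator $ww'$.

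For the second statement, write the given element as $w_1/w^j+tr$, with $w_1\in B[\Theta z]$ and $r\in R$. Then $w_1$ is a unit of $\bA$. Replace $w$ by $ww_1$ and sum a geometric series.
\end{proof}

\begin{proposition} \label{prop:principal}
Let $I$ be a subset of a chart. After shrinking $X$, either $I\subset\{0\}$, or there are a chart $R$ and an element $c\in R$ such that $I\subset cR$ and $I$ contains the product of $c$ with a unit of $\bA$.
\end{proposition}

\begin{proof}
We assume that $I$ does not vanish identically on any large set.

\emph{Step 1: removing the denominator.} Let $I\subset\cl(B\cup\Theta z\cup\{1/w\})$. By Lemma~\ref{lem:monic} and a geometric series, we may assume that $w=H(z)$ with $H\in B\{Y\}$ monic. Each element of $I$ can then be written as $\sum_\beta b_\beta\,\beta(z)$, where $\beta$ runs over the basis in Proposition~\ref{prop:basis} and $(b_\beta)$ is a null family in $B$. Apply Lemma~\ref{lem:content} to these families. We obtain $I=cI'$, where the elements of $I'$ have expansions of the same kind, and some $f\in I'$ has a coefficient equal to $1$. If $\ol{f}\ne0$, we are done.

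Suppose that $\ol{f}=0$. By Proposition~\ref{prop:basis}, applied over $\ol{L}$, the residue of the expansion of $f$ is a non-zero element of $\ol{L}\{Y\}[1/\ol{H}]$. It vanishes at $\ol{z}$. Clearing its denominator and applying Lemma~\ref{lem:approx}, we may write $z=a+tz'$ with $a$ small. Enlarge $B$ to contain $a$ and $1/H(a)$. Since $H(z)\in H(a)+tB[\Theta z']$, we now have $I\subset\cl(B\cup\Theta z')$. This ring is the image of $B\langle\Theta Y\rangle$ under evaluation at $z'$.

\emph{Step 2: the multiplicity.} By Step 1 and Lemma~\ref{lem:content}, after shrinking $X$ we can find data of the following kind: a coordinate $z$, a small ring $B$, an element $c\in B$, a set $J\subset B\langle\Theta Y\rangle$, and an element $F\in J$, such that
\[
I=\{cG(z)\mid G\in J\} \qquad\text{and}\qquad \ol{F}\ne0.
\]
Let $\mu$ be the order of vanishing of the polynomial $\ol{F}$ at the point $(\theta\ol{z})_{\theta\in\Theta}$. Choose the data, over all large subsets of $X$, so that $\mu$ is minimal. If $\mu=0$, then $F(z)$ is a unit after shrinking $X$, and we are done. We suppose that $\mu\ge1$ and construct data with smaller multiplicity.

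\emph{Step 3: a new coordinate.} There is a partial derivative $P$ of $F$, of order $\mu-1$ in the variables $\theta Y$, such that $P(z)$ has residue zero and some $P_\theta(z)$ has non-zero residue. Since $z$ is not small, Proposition~\ref{prop:root} shows that $P(z)$ does not vanish on a large set. After shrinking $X$, we may therefore assume that $P_\theta(z)$ is a unit, and that $P(z)$ is a unit times $\lambda=t^e$, where $1\le e(x)<\infty$ for all $x$. By Proposition~\ref{prop:hensel}, we have $z=a+\lambda z'$ with $P(a)=0$ and $z'\in\bA$. The element $a$ is small by Proposition~\ref{prop:root}, so $z'$ is a coordinate.

Enlarge $B$ to contain $a$ and $\lambda$, and apply Lemma~\ref{lem:content} to the series $G(a+\lambda Y)$ for $G\in J$. We obtain a coefficient $c'$ of one of them such that every series
\[
G'(Y)=G(a+\lambda Y)/c'
\]
lies in $B\langle\Theta Y\rangle$. We have $I=\{cc'G'(z')\mid G\in J\}$.

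Because $\lambda$ is killed by $\Delta$, the coefficient of a monomial of degree $d$ in $G(a+\lambda Y)$ is $\lambda^d$ times its coefficient in $G(a+Y)$. Since $\ol{a}=\ol{z}$, some coefficient of degree $\mu$ in $F(a+Y)$ has non-zero residue. Hence $\ord c'_x\le\mu e(x)$ on a large set. After shrinking $X$, one of the following two cases occurs.
\begin{itemize}
\item We have $\ord c'_x<\mu e(x)$ for all $x$. Choose $G\in J$ such that $G'$ has a coefficient equal to $1$. All coefficients of $G'$ in degree at least $\mu$ have residue zero. Thus $\ol{G'}$ is a non-zero polynomial of degree less than $\mu$, and it vanishes to order less than $\mu$ at every point.
\item We have $\ord c'_x=\mu e(x)$ for all $x$. Apply to $F'$ the partial derivative that takes $F$ to $P$. The value of the result at $z'$ is $\lambda^{\mu-1}P(z)/c'$, which is a unit. Thus $\ol{F'}$ is non-zero and vanishes to order at most $\mu-1$ at $(\theta\ol{z'})_{\theta\in\Theta}$.
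\end{itemize}
Both cases contradict the minimality of $\mu$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:max}]
Let $\cG$ consist of the sets that lie in a chart after shrinking $X$. It satisfies (F1) by definition, (F2) by Lemma~\ref{lem:charts}, and (F3) by Proposition~\ref{prop:principal}.

For (F4), suppose that $\{f\}$ and $fI$ belong to $\cG$. We may assume that $f_x\ne0$ for all $x$. Apply Proposition~\ref{prop:principal} to $\{f\}\cup fI$ to obtain $R$ and $c$. Since $f$ divides every element of this set, it divides $c$. Thus $f/c\in R$ is a unit of $\bA$, and $I\subset(c/f)R$ lies in a chart by Lemma~\ref{lem:charts}.

We have shown that $\cG$ is a $\Delta$-family. It contains $\cF$ and $\{y\}$, which contradicts the maximality of $\cF$.
\end{proof}

\section{Star products} \label{s:star}

Let $L$ be a field with $2r$ commuting derivations $\partial_1,\dots,\partial_r,\delta_1,\dots,\delta_r$. The usual rule for composing symbols,
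\begin{equation} \label{eq:star}
f*g=\sum_{\alpha\in\bN^r}\frac{t^{|\alpha|}}{\alpha!}\,(\delta^\alpha f)(\partial^\alpha g),
\end{equation}
defines an associative product on $L((t))$. We have $t*f=f*t=tf$, and $f*g\equiv fg\pmod t$ for $f,g\in L[[t]]$. By completeness, every non-zero element is invertible. We write $\bS(L)$ for this skew field.

\begin{proposition} \label{prop:weyl}
Each skew field in Theorem~\ref{thm:skew}{\rm (b)} and {\rm (c)} embeds in some $\bS(L)$.
\end{proposition}

\begin{proof}
For (b), take $L=k(p_1,\dots,p_r)$, with $\partial_ip_j=0$ and $\delta_i=\partial/\partial p_i$. The $p_i$ commute in $\bS(L)$, and $p_i*f-f*p_i=t\partial_if$ for $f\in k$. So the map $\sum f_\alpha\partial^\alpha\mapsto\sum f_\alpha t^{-|\alpha|}p^\alpha$ is a ring homomorphism. It is injective, and therefore extends to the Ore field of fractions.

For (c), the Lie algebra $\fg$ acts on the coordinate ring $k[[x_1,\dots,x_r]]$ of its formal group by invariant vector fields. A basis of $\fg$ gives vector fields that are independent at the origin. By the Poincar\'e--Birkhoff--Witt theorem, $U(\fg)$ embeds in the ring of differential operators over the fraction field of $k[[x_1,\dots,x_r]]$. Now apply the previous case.
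\end{proof}

We recall what we need about the free skew field $\bF(k,Z)$ on a set $Z$ \cite{Amitsur,Cohn}. It is generated, as a skew field, by the free associative $k$-algebra on $Z$. A square matrix over this free algebra becomes invertible over $\bF(k,Z)$ if and only if it is {\bf full}. Any homomorphism from the free algebra to a skew field that inverts all full matrices extends to an embedding of $\bF(k,Z)$. Finally, since $k$ is infinite, a matrix is full if and only if it becomes invertible under some substitution $Z\to M_N(k)$ for some $N$ (see also \cite{DM}). The last criterion shows that fullness is unaffected by enlarging $k$ or $Z$. Hence $\bF(k,Z)\subset\bF(k',Z')$ whenever $k\subset k'$ and $Z\subset Z'$.

The next result is a variant of a theorem of Chiba \cite{Chiba}. The first part of its proof is a special case of Cohn's specialization lemma \cite{Cohn}.

\begin{proposition} \label{prop:free}
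Suppose that $k$ is countable and algebraically closed, and that $Z$ is countable. Let $L=k(u,v)$, with $\partial=u\,\partial/\partial u$ and $\delta=v\,\partial/\partial v$. Then $\bF(k,Z)$ embeds in $\bS=\bS(L)$.
\end{proposition}

\begin{proof}
For a full matrix $M$, let $W_M\subset\bS^Z$ be the set of substitutions that make $M$ invertible. It is open in the product of the $t$-adic topologies, which is completely metrizable. There are countably many $M$. By Baire's theorem, it is enough to prove that each $W_M$ is dense.

We first show that $W_M$ is non-empty. Put $q=\exp(t)$, so that $v*u=q\,u*v$. The $k[q^{\pm1}]$-subalgebra $T$ of $\bS$ generated by $u$ and $v$ has basis $\{u^av^b\mid a,b\ge0\}$. It is an iterated Ore extension, and so is a noetherian domain. Choose a substitution $Z\to M_N(k)$ that makes $M$ invertible. Let $\zeta$ be a primitive $N$th root of unity, and choose invertible generators $U,V$ of $M_N(k)$ with $VU=\zeta UV$. The homomorphism
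\[
\rho\colon T\to M_N(k[\alpha,\beta]), \qquad q\mapsto\zeta, \quad u\mapsto\alpha U, \quad v\mapsto\beta V
\]
has kernel $(q-\zeta)T$. Choose $z\in T^Z$ such that $\rho(z)$ specializes to the chosen substitution at $\alpha=\beta=1$. Then $\rho(M(z))$ has non-zero determinant. If $M(z)$ were singular over $\bS$, then by the Ore condition it would kill a non-zero column vector $w$ over $T$. We could take $w$ not divisible by $q-\zeta$, and then $\rho(M(z))$ would kill $\rho(w)\ne0$. Thus $z\in W_M$.

Now let $z_0\in\bS^Z$ be arbitrary. Consider $M(z_0+s(z-z_0))$ as a matrix over $\bS[s]$, where $s$ is a central variable. The Euclidean algorithm makes it triangular by row operations. The diagonal entries are non-zero, since the matrix is invertible at $s=1$. A non-zero polynomial over a skew field has only finitely many central roots. Hence $z_0+t^j(z-z_0)\in W_M$ for all large $j$, and $W_M$ is dense.
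\end{proof}

\section{Proof of main results}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Suppose that no finite subset of $I$ works. We can then choose $f_1,f_2,\ldots\in I$, extensions $L_j$ of $K$, and points $u_j\in L_j[[t]]^n$ such that
\begin{equation} \label{eq:bad}
\ord f_{j+1}(u_j)<\ord f_i(u_j) \qquad\text{for all $i\le j$.}
\end{equation}
By Proposition~\ref{prop:surj}, we may assume that each $L_j$ is linearly surjective. Take $X=\{1,2,\dots\}$ with a non-principal ultrafilter, and regard $u=(u_j)$ as an element of $\bA^n$.

Embed $K[[t]]$ diagonally in $\bA$. Since it is a discrete valuation ring, the sets that lie in $K[[t]]$ after shrinking $X$ form a $\Delta$-family. Extend this to a maximal one. By Theorem~\ref{thm:max}, the $n$ coordinates of $u$ are small, so some small ring contains both them and $K[[t]]$. This ring contains every $f_i(u)$. By (F3), there are an index $i$ and a large set $U$ such that
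\[
\ord f_i(u_j)\le\ord f_\ell(u_j) \qquad\text{for all $j\in U$ and all $\ell$.}
\]
Taking $j\in U$ with $j\ge i$, and $\ell=j+1$, contradicts \eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:skew}]
We first show that each $\bS(L)$ is equationally noetherian. Let $\Sigma$ be a non-empty system of equations over $\bS(L)$ in $y_1,\dots,y_n$. Multiplying each equation by a power of the central element $t$, we may assume that all coefficients lie in $L[[t]]$. Write $g\in\Sigma$ as $g_0+\dots+g_d$, where $g_j$ collects the words with $j$ occurrences of unknowns. Formula \eqref{eq:star} expresses each $g_j$ as an element of $L\{y_1,\dots,y_n\}[[t]]$. Introduce one more differential indeterminate $y_0$, and put
\[
g^\sharp=\sum_{j=0}^d y_0^{d-j}g_j\in L\{y_0,\dots,y_n\}[[t]].
\]
Given $u\in\bS(L)^n$, choose $e\ge0$ with $t^eu\in L[[t]]^n$. Then $g^\sharp(t^e,t^eu)=t^{ed}g(u)$. By Theorem~\ref{thm:basis}, there is a finite $\Sigma_0\subset\Sigma$ such that every common zero in $L[[t]]^{n+1}$ of the $g^\sharp$ with $g\in\Sigma_0$ is a zero of all the $g^\sharp$. Hence $\Sigma_0$ and $\Sigma$ have the same solutions in $\bS(L)$.

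Parts (b) and (c) now follow from Proposition~\ref{prop:weyl}. Suppose that (a) fails for $\bF(k,Z)$. There are then equations $g_1,g_2,\dots$ and points $u_1,u_2,\dots$ such that $u_j$ satisfies $g_1,\dots,g_j$ but not $g_{j+1}$. These data involve countably many elements. So they lie in $\bF(k_0,Z_0)$ for a countable subfield $k_0\subset k$ and a countable subset $Z_0\subset Z$. Passing to the algebraic closure of $k_0$ and applying Proposition~\ref{prop:free}, we embed this skew field in some $\bS(L)$. This contradicts the first paragraph.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopf}]
The ring $M_s(D)$ is equationally noetherian, as one sees by treating matrix entries as unknowns. Let $R$ be the subring generated by a tuple $a=(a_1,\dots,a_n)$, and let $\varphi$ be a surjective endomorphism of $R$. Let $\Sigma_j$ be the set of noncommutative polynomials over $\bZ$ that vanish at $\varphi^j(a)$. Then $\Sigma_0\subset\Sigma_1\subset\cdots$, and the union has the same solutions as some $\Sigma_j$. Thus $\varphi^j(a)$ satisfies $\Sigma_{j+1}$, so $\Sigma_j=\Sigma_{j+1}$. Since $\varphi^j(a)$ generates $R$, this says that $\varphi$ is injective.
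\end{proof}

\end{document}
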